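\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Est}{\mathtt{Est}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Exact Fault-Tolerant Distances in Almost Quadratic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An {\em exact fault-tolerant distance oracle} stores a graph so as to report the distance between two given vertices after at most $f$ given edges or vertices have failed. For weighted directed graphs, the compact oracles with fast queries in the literature handle only $f\le 2$. Those for larger $f$ are restricted to edge failures in undirected graphs, and take $n^{\Omega(f)}$ time to construct.

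We show that for every fixed $f$ and $\eps>0$, every $n$-vertex directed graph with positive real weights has an exact oracle of size $O(n^{2+\eps})$ with constant query time, for both edge and vertex failures. The exponent $2$ is the best possible, already for one source and one failure. The oracle is built by a randomized algorithm in $O(n^{4+\eps})$ time, so none of the three exponents depends on $f$. This also answers a question of Duan and Ren on preprocessing time.

The oracle rests on a structure theorem for replacement paths. Every weighted directed graph has $O(n^{\eps})$ subgraphs such that after any $f$ edge failures, every connected pair has a shortest path made of $O(1)$ pieces, each lying in one of the subgraphs that the failures miss. With a constant number of pieces, a polynomial number of subgraphs is necessary.
\end{abstract}

\section{Introduction}

\paragraph{Background and motivation}
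When a few links or nodes of a network fail, its shortest paths change. The new shortest paths are called {\em replacement paths}, and a basic question is how much one has to keep in advance in order to have all of them available. Parter and Peleg \cite{PP13} answered this for one failure in an unweighted graph, when the object kept is a subgraph. For $\sigma$ sources the answer is $\Theta(\sqrt{\sigma}\,n^{3/2})$ edges. Their work showed that exact distances are much more expensive to protect than approximate ones. With weights the cost becomes quadratic even for one source (see Sec.~\ref{sec:lb}), so in the worst case one must keep essentially the whole graph.

Keeping the graph does not yet make the paths available, since they still have to be recomputed after every failure. This paper asks whether quadratic space also suffices to {\em look them up}. A table of all the answers for $f$ failures has $n^{\Theta(f)}$ entries. Nearly quadratic space is known to suffice for one failure \cite{DTCR08} and for two \cite{DP09}. Duan and Pettie \cite{DP09} concluded from their case analysis that three failures call for a different approach.

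For edge failures in undirected graphs, such an approach was found by Duan and Ren \cite{DR22}. It relies on the {\em restoration lemma} of Afek et al.~\cite{ABKCM02}, which says that a replacement path consists of at most $f+1$ original shortest paths and $f$ additional edges. This lemma is false for vertex failures, and therefore also for directed graphs. For example, take a long unweighted path together with a hub adjacent to all of its vertices. Once the hub fails, the whole path is a replacement path, although none of its subpaths with three edges was a shortest path before.

\paragraph{Contributions}
Throughout, $f$ and $\eps>0$ are arbitrary constants. In Sec.~\ref{sec:prelim} we define {\em restoration covers}, which take the place of the restoration lemma. A cover is a family of subgraphs, chosen before the failures, such that every replacement path splits into a few pieces, each contained in a member with no failed edge. Section~\ref{sec:lb} records two simple lower bounds: an oracle needs $\Omega(n^2)$ bits, and a cover with $K$ pieces needs $\Omega(n^{1/K})$ members.

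In Sec.~\ref{sec:cover} we prove that every weighted directed graph has a cover with $O(n^{\eps})$ members and $O(1)$ pieces (Thm.~\ref{thm:cover}). Moreover, a constant number of members serve all the pairs for a given fault set, and they can be identified in constant time.

In Sec.~\ref{sec:oracle} we derive the main result (Thm.~\ref{thm:oracle}). It is an exact oracle for $f$ edge or vertex failures in directed graphs with arbitrary positive weights, with
\[
\text{size } O(n^{2+\eps}),\qquad \text{query time } O(1),\qquad \text{preprocessing time } O(n^{4+\eps}).
\]
For integer weights, the oracle also returns in constant time the parent of any vertex in a shortest path tree of the surviving graph, from any source. It is thus an implicit form of the multi-source fault-tolerant BFS structure of \cite{PP13}, for all sources and $f$ failures.

The hidden constants grow rapidly with $f$ and $1/\eps$, and we do not optimize them. We leave open whether the factor $n^{\eps}$ in the size of the oracle can be made polylogarithmic.

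\paragraph{Related work}
The subgraph problem of \cite{PP13} was extended to two failures by Parter \cite{P15}, and to any fixed number by Bodwin et al.~\cite{BGPV17}. For weighted directed graphs, Demetrescu et al.~\cite{DTCR08} gave a single-failure oracle of size $O(n^2\log n)$ with constant query time; see also \cite{BK09}. The dual-failure oracle of \cite{DP09} has size $O(n^2\log^3n)$ and query time $O(\log n)$. Algebraic oracles handle many failures in directed graphs \cite{BS19,KS23}, but they require small integer weights and at least linear time per query. For approximate oracles under many failures in undirected graphs, see \cite{CCFK17,DGR21,L26}.

The closest works concern edge failures in undirected graphs. The oracle of \cite{DR22} has size $O(fn^4)$ and query time $f^{O(f)}$. Dey and Gupta \cite{DG24} obtained size $O(f^4n^2\log^2(nW))$ and query time $(f\log(nW))^{O(f^2)}$ for integer weights in $[1,W]$. For polynomially bounded weights their oracle is smaller than ours, with a slower query. Both oracles store fault sets that maximize a distance, found by exhaustive search. Duan and Ren asked whether the resulting $n^{\Omega(f)}$ preprocessing time can be improved.

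Refinements of the restoration lemma appear in \cite{BP21,BW23}. Our covers are also related to the {\em replacement path coverings} of Weimann and Yuster \cite{WY13}, studied further in \cite{KP21,BCCS26}. Those place an entire replacement path of at most $L$ edges in one fault-free subgraph, and use roughly $L^f$ subgraphs. Theorem~\ref{thm:cover} shows that allowing a constant number of pieces removes the need for a bound on $L$.

Several ingredients below are borrowed. The query recursion, which splits a path at a point outside its first and last pieces, is due to \cite{DR22}. Deleting a part of a path that contains a fault, and recursing with one fault fewer, appears in \cite{CCFK17,BGPV17}. We also use hashing as in \cite{WY13,KP21}, ball carving \cite{AP90,LS93}, heavy paths \cite{ST83}, the pivots of Thorup and Zwick \cite{TZ05}, and iterative reweighting with $\eps$-nets \cite{C95,BG95,HW87}. That unique shortest paths have bounded VC-dimension was observed in \cite{ADFGW11}. The grouping of vertices in Lemma~\ref{lem:far} is in the spirit of the pivot-based partitions of \cite{F18}.

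\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation}
Let $G=(V,E)$ be a simple directed graph with $n\ge2$ vertices and positive weights $w$. For a subgraph $G'$, let $\dist(u,v,G')$ be the distance from $u$ to $v$ in $G'$, and let $\dist(u,v)=\dist(u,v,G)$. All subgraphs have vertex set $V$. The {\em roundtrip distance}
\[
\rho(u,v)=\dist(u,v)+\dist(v,u)
\]
is a metric on each strongly connected component. A {\em fault set} is a set $F$ of at most $f$ edges. Vertex failures are reduced to edge failures in Cor.~\ref{cor:vertex}.

Ties are broken as in \cite{PP13}. Number the edges $e_1,e_2,\ldots$ once and for all. The {\em canonical} path $\pi(u,v,G')$ is the shortest $u$--$v$ path in $G'$ that minimizes the sum of $2^i$ over its edges $e_i$. Subpaths of canonical paths are canonical, and a canonical path stays canonical in any smaller subgraph that contains it. The canonical paths from a vertex form an out-tree, and those to a vertex form an in-tree. Each such tree is computable in $O(n^3)$ time, by processing the vertices in order of distance and comparing candidate paths directly.

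For a path $P$, let $P[x,y]$ be its subpath from $x$ to $y$, and let $w(P)$ be its weight. To {\em cut} $P$ is to delete some of its edges. The remaining subpaths, which may be single vertices, are called {\em intervals}. A path of weight at most $c\lambda$ can be cut into at most $c+1$ intervals of weight at most $\lambda$. The {\em span} of a set $U$ on $P$ is the smallest subpath containing $V(P)\cap U$, and may be empty. For a partition $\Pi$ of $V$, the class of $z$ is denoted by $\Pi(z)$.

Space is measured in words. A word holds $O(\log n)$ bits or a real number, and arithmetic and comparisons take unit time. The only real numbers stored by the oracle are sums of $O(n)$ edge weights, and a query only adds and compares them.

\begin{definition}
An {\em $f$-fault oracle} for $G$ is a data structure that, given $s,t\in V$ and a fault set $F$, returns $\dist(s,t,G\setminus F)$.
\end{definition}

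\begin{definition}
An {\em $(f,K)$-restoration cover} of $G$ is a family $\cH$ of subgraphs, together with a nonempty subfamily $\cH(F)\subseteq\cH$ for every fault set $F$, such that
\begin{enumerate}
\item no member of $\cH(F)$ contains an edge of $F$, and
\item every canonical path of $G\setminus F$ is a concatenation of at most $K$ paths, each contained in a member of $\cH(F)$.
\end{enumerate}
\end{definition}

Each of these $K$ paths is then canonical in the member that contains it.

\section{Lower Bounds}
\label{sec:lb}

The first bound is well known (cf.~\cite{DTCR08}). We derive it from a weighted version of the construction of \cite{PP13}.

\begin{observation}
A $1$-fault oracle requires $\Omega(n^2)$ bits in the worst case, even if all queries have the same source.
\end{observation}
\begin{proof}
Take a directed path $s=v_1,\ldots,v_{d+1}$ with unit weights. For $j\le d$, add a vertex $z_j$ and an edge $(v_j,z_j)$ of weight $2(d-j)+1$. Add vertices $x_1,\ldots,x_d$ and an arbitrary set of unit edges $(z_j,x_i)$. When $(v_j,v_{j+1})$ fails, $z_l$ is at distance $2d-l$ from $s$ if $l\le j$, and is unreachable otherwise. Hence $x_i$ is at distance $2d-j+1$ exactly when $(z_j,x_i)$ is present. The answers therefore determine $d^2$ arbitrary bits, and $n=3d+1$.
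\end{proof}

\begin{observation}
Every $(1,K)$-restoration cover of the directed $n$-vertex path has at least $(n-2)^{1/K}$ members.
\end{observation}
\begin{proof}
Let the path be $v_0,\ldots,v_{n-1}$. For $1\le i\le n-2$, some $K$-tuple of members avoids $(v_i,v_{i+1})$ and covers all the earlier edges. Different values of $i$ require different tuples.
\end{proof}

\section{Upper Bound for Restoration Covers}
\label{sec:cover}

This section proves the structure theorem.

\begin{theorem}
\label{thm:cover}
For every $f\ge1$ and $\eps>0$ there is a constant $K$ such that every $G$ has an $(f,K)$-restoration cover $\cH$ with $|\cH|=O(n^{\eps})$ and $|\cH(F)|=O(1)$ for all $F$. A data structure of size $O(n^{2+\eps})$ lists the indices of the members of $\cH(F)$ in $O(1)$ time. Both can be constructed in $O(n^{4+\eps})$ time, with error probability at most $1/(2n)$.
\end{theorem}

Fix an integer $k\ge1$ and put
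\[
q=\max\{\lceil n^{1/k}\rceil,\ \lceil 2\log_2 n\rceil\}.
\]
Thus $q^k\ge n$ and $q=O(n^{1/k})$. In this section, the constants hidden by $O(\cdot)$ may depend on $f$ and $k$, but {\em all exponents of $q$ in cost bounds depend only on $f$}. The value of $k$ is chosen at the end.

The task is to separate a replacement path $P$ from one vertex $z\notin V(P)$, by sets drawn from a small family. The main device is the following. Suppose $P$ meets few classes of some partition. Hashing then separates $z$ from the vertices of $P$ in the other classes, so we may proceed as if the class of $z$ were known in advance. In this way we come to know a center $p$ near $z$, and then a shortest path through a fault. Deleting parts of that path reduces the number of faults. The vertices whose paths to and from $p$ contain no fault are treated by a metric argument.

\subsection{Separation Schemes}

An {\em $f$-instance}, or simply an {\em instance}, is a triple $(P,F,z)$, where $|F|\le f$, $P$ is a canonical path of $G\setminus F$, and $z\in V\setminus V(P)$. There are at most $n^{2f+3}$ instances. Replacing $P$ by a subpath gives another instance. When $F$ and $z$ are clear, we refer to an instance by its path.

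\begin{definition}
A {\em scheme} consists of vertex sets $Y_1=V,Y_2,Y_3,\ldots$ and, for every vertex $z$, a data structure called its {\em selector}. Given a fault set, the selector lists in $O(1)$ time the indices of $O(1)$ sets containing $z$, always including $Y_1$.

The scheme {\em separates} $(P,F,z)$ {\em on} $U\subseteq V$ if $P$ can be cut into $O(1)$ intervals such that, for each interval $I$, some set listed for $z$ and $F$ is disjoint from $V(I)\cap U$. We omit ``on $U$'' when $U\supseteq V(P)$.
\end{definition}

The {\em record} of $z$ consists of its selector and of the bits telling which sets contain $z$. A scheme has {\em cost} $N$ if it has $O(N)$ sets, every selector occupies $O(nN)$ words, and any single record can be computed in $O(n^3N)$ time. The {\em trivial} scheme has only the set $V$.

Each auxiliary object used below (a distance matrix, a tree, a partition or a numbering) is computed by a fixed deterministic procedure in $O(n^3)$ time. Records computed separately are therefore consistent with one another. Our goal is the following lemma.

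\begin{lemma}
\label{lem:main}
Let $c_0=9$ and $c_f=2f(c_{f-1}+f+2)+9$. For every $f\ge0$, every graph has a scheme of cost $q^{c_f}$ that separates all its $f$-instances.
\end{lemma}

Schemes are combined in three ways.

\medskip\noindent{\em Selection.}
Take $M$ schemes of cost $N$, and a rule, stored in $O(n)$ words, that picks $O(1)$ of them in constant time given $F$. Keep all their sets, and list whatever the picked schemes list. The cost is $MN$. The result separates any path that can be cut into $O(1)$ intervals, each separated by a picked scheme. If $M=O(1)$ and all the schemes are picked, we call this their {\em union}.

\medskip\noindent{\em Product.}
Given schemes of costs $N$ and $N'$, take all the intersections $Y_i\cap Y'_j$, and list the intersections of listed sets. The cost is $NN'$. If the factors separate an instance on $U$ and on $U'$ respectively, then the product separates it on $U\cup U'$. To see this, make the cuts of both.

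\medskip\noindent{\em Gluing.}
Let $\Pi$ be a partition of $V$, and suppose each class $C$ has its own scheme of cost $N$, with sets $Y^C_i$. Pad these sequences with copies of $V$ to a common length, and put
\[
Y_i=\bigcup_{C\in\Pi}\bigl(C\cap Y_i^C\bigr).
\]
Each vertex uses its selector from the scheme of its own class. Its record is exactly its record in that scheme, so {\em the cost remains $N$, whatever the number of classes}. If the scheme of $\Pi(z)$ separates $(P,F,z)$, then the glued scheme separates it on $\Pi(z)$.

\medskip
We need two elementary schemes. Write the numbers $0,\ldots,n-1$ with $k$ digits in base $q$, most significant first. For $a\ne b$, the {\em rank} of $a$ relative to $b$ is the first position where they differ. The rank is a monotone function of $a$ on each side of $b$.

\begin{lemma}
\label{lem:digit}
For every $\phi:V\to\{0,\ldots,n-1\}$ there is a scheme of cost $q$ with the following property. It separates $(P,F,z)$ on $U$ whenever the values of $\phi$ on $V(P)\cap U$, read along $P$, avoid $\phi(z)$ and form at most two monotone runs.
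\end{lemma}
\begin{proof}
For each position and digit, take the set of vertices whose value has that digit in that position. List the $k$ sets containing $z$. The sequence of values splits into at most $4k$ stretches of constant rank relative to $\phi(z)$. A stretch of rank $j$ avoids the set listed for position $j$.
\end{proof}

\begin{lemma}
\label{lem:hash}
For every partition $\Pi$ of $V$ and every constant integer $\gamma\ge1$ there is a scheme of cost $q^4$ that separates, on $V\setminus\Pi(z)$, every instance whose path meets at most $\gamma q^3$ classes.
\end{lemma}
\begin{proof}
Number the classes, and draw independent uniformly random functions $h_1,\ldots,h_\nu$ from $\{1,\ldots,n\}$ to $\{1,\ldots,\gamma q^4\}$. For each $j$ and $a$, take the union of the classes that $h_j$ maps to $a$. List the $\nu$ sets containing $z$.

For a fixed instance, the probability that $h_j$ gives $\Pi(z)$ the same value as another class met by $P$ is at most $1/q$. The probability that this happens for every $j$ is at most $n^{-\nu/k}$. By a union bound over the instances, a constant $\nu$ suffices.
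\end{proof}

This is the only use of randomness in the section. The construction applies Lemma~\ref{lem:hash} to $n^{O(1)}$ pairs of a graph and a partition, none of which depends on the random functions. We may therefore draw $h_1,\ldots,h_\nu$ once. For sufficiently large constants $\gamma$ and $\nu$, they serve all the applications with probability at least $1-1/(2n)$.

\subsection{Short Paths Far from the Vertex}

We begin with a standard consequence of ball carving.

\begin{lemma}
\label{lem:carve}
Every undirected graph $\Gamma$ on $V$ has a vertex partition in which any two vertices of a class are at most $2k$ edges apart in $\Gamma$, and every clique meets at most $q^2$ classes.
\end{lemma}
\begin{proof}
Proceed in rounds. At the start of a round, let $X$ be the set of unassigned vertices. While $X\ne\emptyset$, pick $v\in X$, and let $B_j$ be the set of vertices of $X$ within $j$ edges of $v$ in $\Gamma$. Since $q^k\ge n$, some $j<k$ satisfies $|B_{j+1}|\le q|B_j|$. Make $B_j$ a class, and remove $B_{j+1}$ from $X$.

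No edge joins two classes of the same round. Each round assigns at least a $1/q$ fraction of the unassigned vertices. As $q>\ln n$, there are at most $q^2$ rounds.
\end{proof}

\begin{lemma}
\label{lem:far}
There is a constant $\beta=\beta(k)\ge1$ such that for every $\lambda>0$, some scheme of cost $q^4$ separates all instances with $w(P)\le\lambda$ and $\rho(y,z)\ge\beta\lambda$ for every $y\in V(P)$.
\end{lemma}
\begin{proof}
Scale the weights so that $\lambda=1$. Define
\[
\delta_0=0,\qquad \delta_{j+1}=2k(\delta_j+2),\qquad m_j=n/q^j,\qquad B=\delta_{k+1}+1,\qquad \beta=2B.
\]
For $p,y\in V$, let $a_p(y)=\min\{\dist(y,p),B\}$. Call $y$ and $y'$ {\em $(\delta,m)$-close} if $|a_p(y)-a_p(y')|\le\delta$ for all but at most $m$ vertices $p$. Along a chain of close pairs, both parameters add up.

Let $\Pi_0=\{V\}$. For $0\le j\le k$, let $\Gamma_{j+1}$ join the pairs that are $(\delta_j+2,\ m_{j+1}/(2k))$-close, and let $\Pi_{j+1}$ be its partition from Lemma~\ref{lem:carve}. For every $j\le k+1$, any two vertices in one class of $\Pi_j$ are then $(\delta_j,m_j)$-close.

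\smallskip
{\em Claim. If a path $J$ of weight at most $1$ has both endpoints in one class of $\Pi_j$, where $j\le k$, then $J$ meets $O(q^3)$ classes of $\Pi_{j+1}$.}

\smallskip
Let $\ell(y)\in[0,1]$ be the weight of the prefix of $J$ ending at $y$, and put $b_p(y)=a_p(y)+\ell(y)$. By the triangle inequality, each $b_p$ is nondecreasing along $J$. Let $X$ be the set of vertices $p$ for which $a_p$ differs by more than $\delta_j$ at the two endpoints, so $|X|\le m_j$. For $p\notin X$, the function $b_p$ grows by at most $\delta_j+1$ along $J$. Hence $a_p$ varies by at most $\delta_j+2$ on $J$.

The sum $\Phi=\sum_{p\in X}b_p$ is nondecreasing and takes values in $[0,(B+1)m_j]$. Put $\mu=m_{j+1}/(2k)$, and cut $J$ wherever $\lfloor\Phi/\mu\rfloor$ changes. This gives at most $2kq(B+1)+1=O(q)$ intervals. On one interval, at most $\mu$ of the functions $b_p$ with $p\in X$ grow by more than $1$. For the other $p\in X$, the function $a_p$ varies by at most $2$. So each interval is a clique of $\Gamma_{j+1}$, and meets at most $q^2$ classes. This proves the claim.

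\smallskip
The scheme is the union of the schemes of Lemma~\ref{lem:hash} for $\Pi_1,\ldots,\Pi_{k+1}$. Given an instance as in the statement, let $J_0=P$, and let $J_{j+1}$ be the span of $\Pi_{j+1}(z)$ on $J_j$. If $J_j$ is nonempty, its endpoints lie in $\Pi_j(z)$, so the claim applies to it. Removing $J_{j+1}$ from $J_j$ leaves at most two intervals. They avoid $\Pi_{j+1}(z)$ and meet $O(q^3)$ classes of $\Pi_{j+1}$, so they are separated.

It remains to show that $J_{k+1}$ is empty. Let $y\in\Pi_{k+1}(z)$. Since $m_{k+1}<1$, we have $|a_p(y)-a_p(z)|<B$ for all $p$. Taking $p=z$ and $p=y$ gives $\dist(y,z)<B$ and $\dist(z,y)<B$. Thus $\rho(y,z)<\beta$, and $y$ is not on $P$.
\end{proof}

\subsection{Faults on a Known Path or Tree}

We prove Lemma~\ref{lem:main} by induction on $f$. From here until the end of that proof, if $f\ge1$, we assume the lemma for $f-1$ and all graphs.

\begin{lemma}
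\label{lem:path}
Let $f\ge1$, and let $S$ be a canonical path of $G$. Some scheme of cost $q^{c_{f-1}+f+1}$ separates all $f$-instances in which $F$ contains an edge of $S$.
\end{lemma}
\begin{proof}
Number the edges of $S$ consecutively from $0$, using $k$ digits in base $q$. For an edge $e$ of $S$ and a set $\Delta$ of at most $f+1$ digit positions, obtain $G_{\Delta,e}$ from $G$ by deleting the edges of $S$ that agree with $e$ in all the positions of $\Delta$. In particular, $e$ is deleted. This graph depends only on $\Delta$ and on the digits of $e$ in $\Delta$, so there are $O(q^{f+1})$ such graphs.

Take the scheme for $f-1$ faults in each of these graphs, and combine them by selection. Given $F$, the rule finds the first edge $e$ of $S$ in $F$, if there is one. It picks the scheme of $G_{\Delta,e}$ for each of the $O(1)$ sets $\Delta$, and passes to it the fault set $F\cap E(G_{\Delta,e})$, which has at most $f-1$ edges.

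An interval of $P$ contained in $G_{\Delta,e}$ is canonical in $G_{\Delta,e}\setminus F$. It thus gives an $(f-1)$-instance of $G_{\Delta,e}$, and is separated. So it suffices to cut $P$ into $O(1)$ intervals, each contained in some $G_{\Delta,e}$.

Deleting $F$ breaks $S$ into at most $f+1$ {\em segments}, each canonical in $G\setminus F$. Give each of their edges its rank relative to $e$. A segment $S'$ lies on one side of $e$, so the rank changes at fewer than $k$ of its vertices. Let $b$ be such a vertex, and list the edges common to $P$ and $S'$ in the order in which $P$ traverses them.

Suppose that an edge $g$ lying before $b$ on $S'$ is immediately followed in this list by an edge $g'$ lying after $b$. Both $P$ and $S'$ are canonical in $G\setminus F$, so they coincide from $g$ to $g'$. Hence $g$ and $g'$ are the two edges of $S'$ at $b$. The list therefore crosses $b$ at most once in the forward direction, and so at most three times altogether. It follows that the rank changes at most $3k$ times along the list.

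For every segment, cut $P$ at each edge whose rank differs from that of its predecessor in the segment's list. This makes at most $3k(f+1)$ cuts. In a resulting interval $I$, all the edges from one segment have the same rank. Let $\Delta$ be the set of ranks occurring in $I$, so $|\Delta|\le f+1$. Every edge of $S$ in $I$ differs from $e$ in a position of $\Delta$. Hence $I$ is contained in $G_{\Delta,e}$.
\end{proof}

Let $M=q^{f(c_{f-1}+f+2)}$ if $f\ge1$, and $M=1$ if $f=0$. Then $q^{c_f}=M^2q^9$.

\begin{lemma}
\label{lem:tree}
Let $T$ be the canonical in-tree or out-tree of a vertex in $G$. Some scheme of cost $M$ separates every $f$-instance on the set of vertices of $T$ whose tree path contains an edge of $F$.
\end{lemma}
\begin{proof}
For $f=0$ this set is empty, so let $f\ge1$. Define the {\em level} of a tree edge as $\lfloor\log_2 a\rfloor$, where $a$ is the number of vertices whose tree path uses it. Levels are monotone along tree paths, and an edge has at most one child edge of its own level. So the edges of one level split into maximal vertical paths, which we call {\em chains}. Each chain is a canonical path, and each tree path uses at most one chain of each level.

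For a chain $S$, let $C_S$ be the set of vertices whose tree path uses an edge of $S$. For a level $l$, let $\Pi_l$ be the partition consisting of the sets $C_S$ for the chains of level $l$, together with one class for the remaining vertices. Let $\mathcal A_l$ be the union of two schemes.
\begin{enumerate}
\item The first is glued over $\Pi_l$. The class $C_S$ uses the scheme of Lemma~\ref{lem:path} for $S$, and the remaining class uses the trivial scheme.
\item For the second, number the classes of $\Pi_l$ in binary. For each position and bit, take the union of the classes having that bit in that position. Whenever a failed edge lies on a chain $S$ of level $l$ and $z\notin C_S$, list one of these sets that contains $z$ and misses $C_S$. A table of $O(n)$ words provides its index.
\end{enumerate}
If a chain $S$ of level $l$ contains a failed edge, then $\mathcal A_l$ separates the instance on $C_S$. The first scheme does so if $z\in C_S$, and the second does so otherwise.

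Combine the $O(q)$ schemes $\mathcal A_l$ by selection, picking the levels of the failed tree edges. The result has cost $q^{c_{f-1}+f+2}$. The product of $f$ copies of it separates the instance on the union of the sets $C_S$ over the at most $f$ chains containing a failed edge. This union includes every vertex whose tree path meets $F$.
\end{proof}

\subsection{A Known Center}

The next lemma separates a path from $z$, except for a few intervals that are much closer to $z$ than a given center is.

\begin{lemma}
\label{lem:center}
Let $p\in V$, and let $X$ be its strongly connected component. There is a scheme $\mathcal C_p$ of cost $M^2q^5$ with the following property. For every $f$-instance with $V(P)\cup\{z\}\subseteq X$, the path $P$ can be cut into $O(1)$ intervals, each of which is either separated by $\mathcal C_p$ or consists of vertices $y$ with
\begin{equation}
\label{eq:near}
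\rho(y,z)\le\rho(z,p)/(3k).
\end{equation}
\end{lemma}
\begin{proof}
Let $\theta_0=0$. Let $\theta_{j+1}$ be the least value $\rho(y,p)$, over $y\in X$, that exceeds $2\theta_j$, as long as there is one. For $y\in X$, let $\sigma(y)$ be the index $j$ with $\theta_j\le\rho(y,p)\le2\theta_j$. Put $\sigma=0$ outside $X$. The scheme $\mathcal C_p$ is the product of the following schemes.
\begin{enumerate}
\item[(a)] The two schemes of Lemma~\ref{lem:tree} for the in-tree and the out-tree of $p$.
\item[(b)] The scheme that lists the set of all $y$ with $\sigma(y)\equiv\sigma(z)\pmod2$.
\item[(c)] The scheme of Lemma~\ref{lem:digit} for $\sigma$.
\item[(d)] A scheme glued over the classes $\sigma^{-1}(j)$. Class $j\ge1$ uses Lemma~\ref{lem:far} with $\lambda=\theta_j/(9k\beta)$, and class $0$ uses the trivial scheme.
\end{enumerate}
Its cost is $M^2\cdot q\cdot q^4$.

Fix an instance. Let $U$ be the set of $y\in X$ for which both $\pi(y,p,G)$ and $\pi(p,y,G)$ avoid $F$. Factor (a) separates $P$ on $X\setminus U$. If $y_1,y_3\in U$ appear on $P$ in this order, then a walk from $y_1$ through $p$ to $y_3$ survives, and so
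\begin{equation}
\label{eq:short}
w(P[y_1,y_3])\le\dist(y_1,p)+\dist(p,y_3).
\end{equation}
For any $y_2$ between them, this gives
\[
\rho(y_2,p)\le\dist(p,y_1)+w(P[y_1,y_3])+\dist(y_3,p)\le\rho(y_1,p)+\rho(y_3,p).
\]
Let $j=\max\{\sigma(y_1),\sigma(y_3)\}$. The right side is at most $4\theta_j$, whereas $\theta_{j+2}>4\theta_j$ if it is defined. Therefore $\sigma(y_2)\le j+1$. If the three values of $\sigma$ have the same parity, then $\sigma(y_2)\le j$.

Now read $\sigma$ along $P$ on the vertices of $U$ whose value has the parity of $\sigma(z)$. By the last inequality, this sequence is nonincreasing up to a minimum and nondecreasing afterwards. Factor (c) thus separates $P$ on those of these vertices whose value differs from $\sigma(z)$. Factor (b) deals with the other parity. Altogether, factors (a)--(c) separate $P$, and every subpath of $P$, on $X\setminus U^*$, where
\[
U^*=\{y\in U:\sigma(y)=\sigma(z)\}.
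\]

Let $Q$ be the span of $U^*$ on $P$. The at most two intervals of $P$ outside $Q$ are separated. If $Q$ is empty we are done. This includes the case $z=p$, in which $U^*=\{z\}$.

Otherwise put $\theta=\theta_{\sigma(z)}$, so $0<\theta\le\rho(z,p)$, and put $\tau=\theta/(9k)$. By (\ref{eq:short}), $w(Q)\le4\theta$. Cut $Q$ into $O(1)$ intervals of weight at most $\tau/\beta$. In each such interval $J$, let $I$ be the span of the vertices $y$ with $\rho(y,z)\le\tau$. The at most two intervals of $J$ outside $I$ satisfy the hypothesis of Lemma~\ref{lem:far} with $\lambda=\tau/\beta$. So factor (d) separates them on $U^*$, and $\mathcal C_p$ separates them.

Finally, if $I$ is nonempty and runs from $y'$ to $y''$, then every $y$ on $I$ satisfies
\[
\rho(y,z)\le\dist(z,y')+w(I)+\dist(y'',z)\le3\tau\le\rho(z,p)/(3k). \qedhere
\]
\end{proof}

\subsection{Completing the Construction}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
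We first choose sets $V=A_0\supseteq A_1\supseteq\cdots\supseteq A_k$, working separately in each strongly connected component $X$. Suppose $a=|A_i\cap X|$. If $a\le q^2$, keep one vertex of $A_i\cap X$ in $A_{i+1}$. Otherwise choose $A_{i+1}\cap X$ greedily so that it contains, for every $z\in X$, one of the $q^2$ vertices of $A_i$ nearest to $z$ under $\rho$. Each greedy step serves at least a $q^2/a$ fraction of the remaining vertices $z$. Hence at most $1+a\ln n/q^2\le a/q$ vertices are chosen. Since $q^k\ge n$, the set $A_k$ has exactly one vertex in each component.

Let $p_i(y)$ be a vertex of $A_i$ nearest to $y$ under $\rho$, and let $r_i(y)=\rho(y,p_i(y))$. Thus $r_0(y)=0$. By construction, for all $z$ and all $j<k$,
\begin{equation}
\label{eq:bunch}
\bigl|\{p\in A_j:\rho(z,p)<r_{j+1}(z)\}\bigr|\le q^2 .
\end{equation}

Let $\Pi_i$ partition $V$ according to $p_i$. Glue over $\Pi_i$, using $\mathcal C_p$ for the class with center $p$. Let $\mathcal S_i$ be the product of this glued scheme and the scheme of Lemma~\ref{lem:hash} for $\Pi_i$. Also number the components in topological order, and apply Lemma~\ref{lem:digit} to this numbering. The final scheme is the union of this last scheme and $\mathcal S_0,\ldots,\mathcal S_k$. Its cost is $M^2q^9=q^{c_f}$.

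Fix an instance. The component number is monotone along $P$. So the vertices of $P$ outside the component of $z$ form at most two intervals, which are separated by Lemma~\ref{lem:digit}. We may therefore assume that $P$ lies in the component of $z$.

Call a subpath of $P$ {\em $i$-thin} if it meets at most $q^2$ classes of $\Pi_i$. We show by induction on $i$ that every $i$-thin subpath is separated. This suffices, since $P$ is $k$-thin.

Take an $i$-thin subpath, and cut it as in Lemma~\ref{lem:center} with $p=p_i(z)$. An interval separated by $\mathcal C_p$ is separated on $\Pi_i(z)$ by the glued scheme, and on $V\setminus\Pi_i(z)$ by hashing. It is thus separated by $\mathcal S_i$.

Any other interval $I$ satisfies (\ref{eq:near}). As $z\notin V(I)$, this forces $r_i(z)>0$. In particular, there is no such interval when $i=0$. Since $r_0(z)=0$ and $i\le k$, some $j<i$ has $r_{j+1}(z)-r_j(z)\ge r_i(z)/k$. For every $y$ on $I$,
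\[
\rho(z,p_j(y))\le\rho(z,y)+\rho(y,p_j(z))\le2\rho(z,y)+r_j(z)\le\frac{2r_i(z)}{3k}+r_j(z)<r_{j+1}(z).
\]
By (\ref{eq:bunch}), $I$ is $j$-thin, and the induction hypothesis applies. Each of the at most $k+1$ stages multiplies the number of intervals by a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $k=\lceil fc_f/\eps\rceil$, and take the scheme of Lemma~\ref{lem:main}. The family $\cH$ has members of two kinds. Below, $F=\{g_1,\ldots,g_r\}$ is a fault set and $z_j$ is the tail of $g_j$.

A member of the first kind is specified by at most $f$ sets of the scheme. It is obtained from $G$ by deleting every edge whose tail lies in one of these sets. We put in $\cH(F)$ all the members obtained by choosing, for each $j$, one set listed for $z_j$ and $F$.

For the second kind, name the edges of $G$ by distinct strings of $2k$ digits in base $q$. A member is specified by at most $f$ pairs of a position and a digit. It is obtained by deleting every edge that matches one of the pairs. We put in $\cH(F)$ all the members obtained by choosing, for each $j$, one pair matched by $g_j$.

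The members of $\cH(F)$ avoid $F$, and they are listed in constant time. Every edge outside $F$ lies in a listed member of the second kind, since it differs from each $g_j$ in some position.

Let $P$ be a canonical path of $G\setminus F$. Removing $z_1,\ldots,z_r$ from $P$ leaves at most $f+1$ subpaths, and each of them forms an instance with every $z_j$. Make all the cuts provided by the scheme for these instances. Each resulting interval avoids some listed set of every $z_j$, so it lies in a listed member of the first kind. There are $O(1)$ intervals, and only $O(1)$ edges of $P$ lie outside them. Each of those edges is taken as a piece by itself.

The family has $O(q^{fc_f})=O(n^\eps)$ members. The $n$ selectors occupy $O(n^2q^{c_f})$ words. The $n$ records are computed in $O(n^4q^{c_f})$ time, and each member is then obtained in $O(n^2)$ time.
\end{proof}

\section{An Exact Oracle with Constant Query Time}
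\label{sec:oracle}

We now prove the main result.

\begin{theorem}
\label{thm:oracle}
Fix $f\ge1$ and $\eps>0$. Every $n$-vertex directed graph with positive real weights has an $f$-fault oracle of size $O(n^{2+\eps})$ with a deterministic query algorithm running in $O(1)$ worst-case time. A randomized algorithm constructs it in $O(n^{4+\eps})$ time. With probability at least $1-1/n$, the constructed oracle is correct on all queries.
\end{theorem}

Let $\cH$ and $K$ be given by Thm.~\ref{thm:cover} with $\eps/4$ in place of $\eps$, and let $h=|\cH|$. A {\em base path} is a canonical path of a member of $\cH$. A {\em route} is a walk presented as a concatenation of at most $K$ base paths. Every canonical replacement path is a route, and the query algorithm has to find where its pieces meet.

For this purpose, \cite{DR22} stores a fault set that maximizes the distance, as such a set must hit every shorter path. We replace it by a fractional object, which can be computed efficiently, and then round. The rounding uses the $\eps$-net theorem \cite{HW87} in the following form.

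\begin{quote}
For every $d$ and $\eta>0$ there is an integer $b$ with the following property. Given a set system of VC-dimension at most $d$ and a probability distribution on its finite ground set, $b$ independent samples hit all the sets of measure greater than $\eta$ with probability at least $1/2$.
\end{quote}

\begin{lemma}
\label{lem:table}
Let $u\ne v$ be vertices and let $E'\subseteq E$. There are a value $D\in(0,\infty]$ and sets $Z_H\subseteq E'$ of size $O(1)$, one for each $H\in\cH$, such that the following hold.
\begin{enumerate}
\item[(a)] $\dist(u,v,G\setminus F)\le D$ for every fault set $F\subseteq E'$.
\item[(b)] Let $P_1\circ\cdots\circ P_j$ be a $u$--$v$ route of weight less than $D$, where $P_i$ is canonical in $H_i\in\cH$. Then some $P_i$ contains an edge of $Z_{H_i}$.
\end{enumerate}
Given the canonical out-trees of the members of $\cH$, these can be computed in $O(hn^2\log n)$ time, with failure probability at most $n^{-c}$ for any desired constant $c$.
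\end{lemma}
\begin{proof}
Give each edge of $E'$ a {\em price} of $1$, and all other edges price $0$. Call a base path {\em cheap} if its total price is at most a $1/(4fK)$ fraction of the total price of $E'$.

Perform $R=\lfloor4f\log_2n\rfloor+1$ rounds. In each round, find a $u$--$v$ route of minimum weight among those made of cheap base paths. Then double the price of every edge that it uses, once per edge. If some round finds no such route, stop, set $D=\infty$, and call that round {\em critical}. Otherwise let $D$ be the largest weight of the $R$ routes, and call a round attaining it critical.

For (a), we may assume that $D<\infty$. A round multiplies the total price by at most $1+1/(4f)\le2^{1/(2f)}$. So an edge of $E'$ that lies on $l$ of the routes satisfies $2^l\le n^2\,2^{R/(2f)}$. This gives
\[
l\le2\log_2n+R/(2f)<R/f .
\]
A fault set $F\subseteq E'$ therefore misses one of the $R$ routes, which proves (a).

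For (b), use the prices at the start of the critical round. Every $u$--$v$ route of weight less than $D$ has a piece that is not cheap. It is thus enough that $Z_H$ hits every canonical path of $H$ that is not cheap. If $E'=\emptyset$, there is no such path.

The intersection of a canonical path of $H$ with an edge set $A$, if nonempty, is determined by the first and last edges of $A$ on the path. Hence there are at most $|A|^2+1$ such intersections. As $5^2+1<2^5$, the canonical paths of $H$, viewed as edge sets, have VC-dimension at most $4$. By the $\eps$-net theorem with $\eta=1/(4fK)$, a sample of $O(1)$ edges, drawn in proportion to their prices, is a valid $Z_H$ with probability at least $1/2$. A sample is checked in $O(n^2)$ time by traversing the $n$ out-trees of $H$, and we try $O(\log n)$ samples.

It remains to implement a round. Prices are integers of $O(\log n)$ bits. Traversing all the out-trees gives the price of every base path in $O(hn^2)$ time. For each ordered pair of vertices, keep a cheap base path of minimum weight. Then $K$ iterations of the Bellman--Ford algorithm find the required route in $O(n^2)$ time.
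\end{proof}

\paragraph{The Algorithm}
For all $u\ne v$ and all $H,H'\in\cH$, apply Lemma~\ref{lem:table} with
\[
E'=E\setminus\bigl(E(H)\cup E(H')\bigr).
\]
Store the resulting value as $D(u,v,H,H')$, and the resulting sets as $Z(u,v,H,H',H'')$ for $H''\in\cH$. Store also the edge weights and the data structure that lists $\cH(F)$.

Given a query $(s,t,F)$, compute $\cH(F)$ and return $\Est(s,t,K)$, defined recursively as follows. If $u=v$, then $\Est(u,v,j)=0$. If $u\ne v$ and $j=0$, then $\Est(u,v,j)=\infty$. Otherwise $\Est(u,v,j)$ is the minimum, over all $H,H',H''\in\cH(F)$, of the values
\begin{enumerate}
\item $D(u,v,H,H')$, and
\item $\Est(u,a,j-1)+w(a,b)+\Est(b,v,j-1)$ for $(a,b)\in Z(u,v,H,H',H'')\setminus F$.
\end{enumerate}

\paragraph{Analysis}
We first verify the answers, and then bound the resources.

\begin{lemma}
\label{lem:correct}
$\Est(s,t,K)=\dist(s,t,G\setminus F)$.
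\end{lemma}
\begin{proof}
First, $\Est(u,v,j)\ge\dist(u,v,G\setminus F)$ for all $u,v,j$. Indeed, the members of $\cH(F)$ avoid $F$, so Lemma~\ref{lem:table}(a) applies to each value of the first type. For values of the second type, use induction on $j$ and the triangle inequality in $G\setminus F$.

For the other direction, let $P=P_1\circ\cdots\circ P_r$ be a canonical $u$--$v$ path of $G\setminus F$, where $r\le j\le K$ and each $P_i$ lies in some $H_i\in\cH(F)$. We show by induction on $j$ that $\Est(u,v,j)\le w(P)$.

This is clear if $u=v$, which covers $j=0$. It is also clear if $D(u,v,H_1,H_r)\le w(P)$. Otherwise, by Lemma~\ref{lem:table}(b), some $P_i$ contains an edge $(a,b)$ of $Z(u,v,H_1,H_r,H_i)$. This edge belongs to neither $H_1$ nor $H_r$, so $1<i<r$. Consequently, $P[u,a]$ and $P[b,v]$ each consist of at most $r-1$ pieces lying in members of $\cH(F)$. Moreover, $(a,b)\notin F$, since it lies on $P$. By the induction hypothesis, the value of the second type for this edge is at most $w(P)$.

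If $t$ is reachable from $s$ in $G\setminus F$, then the cover gives such a decomposition of $\pi(s,t,G\setminus F)$ with $r\le K$. Otherwise the first paragraph shows that the answer is $\infty$.
\end{proof}

The recursion has constant depth and constant branching, so a query takes $O(1)$ time. The tables occupy $O(n^2h^3)$ words. Computing the $hn$ canonical out-trees takes $O(hn^4)$ time, and filling the tables takes $O(h^3n^4\log n)$ time. Since $h=O(n^{\eps/4})$, these bounds are within those claimed. For a sufficiently large constant $c$, all the applications of Lemma~\ref{lem:table} succeed with probability at least $1-1/(2n)$. Together with Thm.~\ref{thm:cover}, this proves Thm.~\ref{thm:oracle}. \qed

\begin{corollary}
\label{cor:vertex}
Theorem~\ref{thm:oracle} also holds for any combination of at most $f$ edge and vertex failures, in directed or undirected graphs.
\end{corollary}
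\begin{proof}
Replace each undirected edge by two opposite edges, which fail together. Let $\mu$ be half the minimum weight. Replace each vertex $v$ by an edge $(v^-,v^+)$ of weight $\mu$, and each edge $(u,v)$ by an edge $(u^+,v^-)$ of weight $w(u,v)-\mu$. The failure of $v$ becomes the failure of $(v^-,v^+)$. For surviving $s$ and $t$, the distance from $s^+$ to $t^+$ is the required one. The new graph has $2n$ vertices, and a query has at most $2f$ failed edges.
\end{proof}

\begin{corollary}
For positive integer weights, within the same bounds, one can report the parent of any reachable vertex $t\ne s$ in a shortest path tree of $G\setminus F$ rooted at $s$. In particular, a replacement path can be reported in constant time per edge.
\end{corollary}
\begin{proof}
Identify $V$ with $\{0,\ldots,n-1\}$ and multiply all the weights by $n$. For every vertex $t$ add a sink $t'$. For every edge $(a,t)$ of original weight $w(a,t)$, add an edge $(a,t')$ of weight $n\,w(a,t)+a$, which fails together with $(a,t)$. After the failures, the distance from $s$ to $t'$ is $n\cdot\dist(s,t,G\setminus F)+a$, where $a$ is the least vertex that immediately precedes $t$ on a shortest path. One query therefore reveals $a$. Since the weights are positive, these parents form a tree.
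\end{proof}

\end{document}
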